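\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\matr}[1]{\begin{bmatrix}#1\end{bmatrix}}

\title{Sharp bounds for the number of steps of the symmetric\\ QR algorithm with Wilkinson's shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The QR algorithm with Wilkinson's shift is a standard way to compute the eigenvalues of a symmetric tridiagonal matrix. For a matrix of order $n$ and a relative deflation tolerance $\eps$, its ultimately superlinear convergence suggests a total of $O(n\log\log(1/\eps))$ steps. The worst-case guarantee, which dates from the 1970s, is $O(n\log(1/\eps))$. We close this gap. In exact arithmetic, with deflation at the converging end of the matrix, the algorithm finds all the eigenvalues in at most $Cn\log\log(1/\eps)$ steps. The constant $C$ is absolute, and nothing is assumed about gaps or clusters. The order of the bound is sharp. We also show that a single eigenvalue can take of the order of $\log(1/\eps)$ steps, so the bound cannot be proved one eigenvalue at a time. The proof shows that slow convergence leaves behind a graded structure that speeds up the computation of later eigenvalues. To follow this structure through a deflation, we bound eigenvector components in terms of a single residual and the distance to a remote part of the spectrum.
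\end{abstract}

\section{Introduction}\label{sec:intro}

A dense symmetric eigenvalue problem is usually solved by reducing the matrix to tridiagonal form and then iterating. The classical iteration is the QR algorithm with Wilkinson's shift \cite{Wilkinson68}, \cite[Ch.~8]{Parlett}. It always converges, and in practice it takes about two steps per eigenvalue. The usual explanation is that the convergence is superlinear, so that the cost should grow only like $\log\log(1/\eps)$ as the tolerance $\eps$ decreases; see, e.g., \cite[Lecture~25]{TB}. This explanation is not a proof. Superlinear convergence sets in only when the residual is small compared with the gaps between nearby eigenvalues, and a matrix can have gaps at every scale between $\eps$ and $1$.

In this paper we determine the order of the worst-case number of steps. The usual estimate turns out to be false for individual eigenvalues, and true for the whole computation.

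\medskip\noindent\textbf{Notation.} We write $\|\cdot\|$ for the Euclidean and spectral norms and $e_j$ for the $j$th coordinate vector. A symmetric tridiagonal matrix $T$ has diagonal entries $\alpha_1,\alpha_2,\dots$ and off-diagonal entries $\beta_1,\beta_2,\dots$. Signs can be changed by a diagonal similarity, so we take $\beta_j\ge0$. We set $\beta_1=0$ for a matrix of order one. The matrix is \emph{unreduced} if all its off-diagonal entries are nonzero. As in \cite{Parlett}, we use the QL form of the algorithm, which is QR with the rows and columns numbered backwards. Eigenvalues then appear in the top left corner.

\paragraph{The algorithm and the quantity to be bounded}
Let $T$ be unreduced of order $n$, scaled so that $\|T\|\le1$, and let $0<\eps\le1/16$. The algorithm repeats the following until no rows remain.
\begin{itemize}
\item If $\beta_1\le\eps$, output $\alpha_1$ and delete the first row and column. This is a \emph{deflation}.
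\item Otherwise, let $\sigma$ be an eigenvalue of the leading $2\times2$ submatrix that is closest to $\alpha_1$, with ties broken arbitrarily. Factor $T-\sigma I=QL$, with $Q$ orthogonal and $L$ lower triangular with nonnegative diagonal, and replace $T$ by $Q^TTQ$. This is a \emph{step}.
\end{itemize}
If the input is not unreduced, each of its unreduced blocks is treated separately. A deflation together with the steps since the previous deflation is a \emph{phase}, so there are $n$ phases. We want to bound the total number of steps, $N(T,\eps)$.

Arithmetic is exact throughout. Only $\beta_1$ is tested for negligibility; we return to this point in Section~\ref{sec:disc}. A step costs $O(n)$ operations. Each deflation changes the matrix by at most $\eps$ in norm, so the outputs match the eigenvalues of $T$ to within $n\eps$.

\paragraph{Literature review}
Wilkinson \cite{Wilkinson68} proved that the steps drive $\beta_1$ to zero for every $T$, and that the rate is ultimately at least quadratic. Dekker and Traub \cite{DT} and Hoffmann and Parlett \cite{HP} showed that the convergence is at least linear from the outset. A phase therefore has $O(\log(1/\eps))$ steps, and
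\begin{equation}\label{eq:old}
N(T,\eps)=O\bigl(n\log(1/\eps)\bigr).
\end{equation}
To our knowledge this is still the best bound that holds for all symmetric tridiagonal matrices. Banks, Garza-Vargas and Srivastava \cite{BGS} obtained a linear rate for a family of shifts on Hessenberg matrices, again with a logarithmic number of steps per deflation.

The ultimate rate is well understood. Leite, Saldanha and Tomei \cite{LST13} showed that it is cubic unless three eigenvalues form an arithmetic progression, in which case it can be only quadratic \cite{LST10}. These results concern a fixed spectrum, and they do not give a bound that is uniform in $T$. Other methods for the tridiagonal problem have better complexity than QR \cite{BP}. Our subject is the QR algorithm itself.

A deflation drops a small off-diagonal block. The effect of this on the eigenvalues is described sharply by quadratic residual bounds \cite{LiLi,ZhangLi}. Haas and Nakatsukasa \cite{HN}, building on \cite{Nak12}, derived such bounds for Ritz values from estimates of eigenvector components. Their estimates involve each residual separately. The gap that governs them is the large one, to the remote part of the spectrum, so clusters do no harm. We use similar estimates for a different purpose. We need to know what a deflation does to the eigenvector components themselves, including those that are far smaller than $\eps$.

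\paragraph{Key contributions}
We prove that for $n\ge3$ and $0<\eps\le1/16$,
\begin{equation}\label{eq:goal}
\sup_{\|T\|\le1}N(T,\eps)=\Theta\bigl(n\log\log(1/\eps)\bigr),
\end{equation}
with absolute constants. In particular, QR computes all the eigenvalues to accuracy $\tau\|T\|$ in $O(n^2\log\log(n/\tau))$ operations, whatever the spectrum. We also construct matrices whose first phase has about $\frac14\log_2(1/\eps)$ steps. The classical bound for a single phase is therefore sharp up to a constant, and \eqref{eq:goal} holds because slow phases cannot occur often.

Section~\ref{sec:basic} recalls the facts that we need and outlines the argument. Section~\ref{sec:upper} proves the upper bound, and Section~\ref{sec:lower} gives the two examples that establish sharpness. Section~\ref{sec:disc} discusses the scope of the results.

\section{Basic approach}\label{sec:basic}

Let $T$ be unreduced, with eigenvalues $\lambda_j$ and orthonormal eigenvectors $v_j$. Its \emph{spectral measure} $\mu$ is the probability measure with mass $(e_1^Tv_j)^2$ at $\lambda_j$. The following facts are standard \cite{Parlett,KG}. A tridiagonal matrix of order $n$ is unreduced exactly when $\mu$ has $n$ atoms, and it is then determined by $\mu$. The mean of $\mu$ is $\alpha_1$, its variance is $\beta_1^2$, and $(\beta_1\beta_2)^2$ is the minimum of $\int h^2d\mu$ over monic quadratics $h$.

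Consider a step, and use primes for the quantities after it. Let $r=L_{11}$, and let $q_j$ be the columns of $Q$. Transposing the factorization gives $(T-\sigma I)q_1=re_1$. Hence
\begin{equation}\label{eq:r}
r^2=(\alpha_1'-\sigma)^2+(\beta_1')^2 .
\end{equation}
If $\sigma$ is not an eigenvalue, then $r>0$ and
\begin{equation}\label{eq:measure}
d\mu'(\lambda)=\frac{r^2}{(\lambda-\sigma)^2}\,d\mu(\lambda).
\end{equation}
If $\sigma$ is an eigenvalue, we call the step \emph{exact}. Then $r=0$, $q_1$ is an eigenvector, and a deflation follows. Since $Q$ is lower Hessenberg, $e_1$ lies in the span of $q_1$ and $q_2$. So the spectral measure of the deflated matrix is $\mu$ with its atom at $\sigma$ removed, renormalized. In all cases, every phase starts with an unreduced matrix.

Within a phase, let $a_t$, $b_t$ and $\mu_t$ denote $\alpha_1$, $\beta_1$ and $\mu$ after $t$ steps. Let $\sigma_t$ and $r_t$ be the values of $\sigma$ and $r$ in the next step, which we call step $t$. The following lemma is essentially due to Hoffmann and Parlett \cite{HP}. We include the proof because we need this particular form.

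\begin{lem}\label{lem:HP}
Within a phase, for all $t,j\ge0$ for which the quantities are defined,
\begin{gather}
b_{t+1}\le r_t\le\sqrt2\,b_t,\qquad \max\{b_{t+j},r_{t+j}\}\le2^{1-j/6}b_t,\label{eq:decay}\\
\max\{|a_{t+j}-a_t|,\ |\sigma_{t+j}-a_t|\}\le40\,b_t.\label{eq:drift}
\end{gather}
\end{lem}

\begin{proof}
Put $\bar\alpha_i=\alpha_i-\sigma$. The choice of $\sigma$ gives $\bar\alpha_1\bar\alpha_2=\beta_1^2$ and $|\bar\alpha_1|\le\beta_1$. Suppose that the step is not exact, so that the order is at least three. The vector $x=(T-\sigma I)^{-1}e_1$ has norm $1/r$ and satisfies
\[
\bar\alpha_1x_1+\beta_1x_2=1,\qquad \beta_1x_1+\bar\alpha_2x_2+\beta_2x_3=0 .
\]
The first equation gives $x_1^2+x_2^2\ge1/(2\beta_1^2)$. Eliminating $x_1$ and $x_2$ gives $|x_3|=\beta_1/(|\bar\alpha_1|\beta_2)\ge1/\beta_2$. Therefore
\[
r^2\le\min\{2\beta_1^2,\ \beta_1\beta_2/\sqrt2\},
\]
and so $r^3\le\Pi:=\beta_1^2\beta_2$. By \eqref{eq:r}, $\beta_1'\le r$. Taking $h=(\lambda-\sigma)(\lambda-\alpha_1)$ and using \eqref{eq:measure}, we get $\beta_1'\beta_2'\le r\beta_1$. Thus
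\[
\Pi'\le\beta_1r^2\le\min\{2\beta_1^3,\ \Pi/\sqrt2\}.
\]
It follows that $r_{t+j}\le2^{1/2-j/6}b_t$ for $j\ge0$, which is also trivially true if step $t+j$ is exact. This proves \eqref{eq:decay}. Finally, $|\sigma_i-a_i|\le b_i$ and $|a_{i+1}-\sigma_i|\le r_i$. Summing over $i\ge t$ gives \eqref{eq:drift}, because $4/(1-2^{-1/6})<40$.
\end{proof}

The lemma gives \eqref{eq:old} at once. To do better, we look at what a long phase leaves behind. The convergence can remain slow only if the iteration keeps meeting other eigenvalues at smaller and smaller distances $g$. Having met one, it moves on to a smaller scale. By \eqref{eq:measure}, each further step then increases the weight of that eigenvalue relative to everything much farther away. We call such an eigenvalue, or group of eigenvalues, an \emph{anchor}.

While an anchor at distance $g$ is in place, a new phase cannot start at a scale much larger than $g$. The algorithm must therefore work its way back through the scales of its anchors, and we show that on average a deflation takes it past only a bounded number of them. So there are $O(n)$ anchors in total. Between two anchors the convergence is superlinear, and there are $O(\log\log(1/\eps))$ steps.

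The difficulty is that the weight of an anchor can be far below $\eps$, whereas a deflation perturbs the matrix by up to $\eps$. Normwise perturbation bounds say nothing about such weights. We need bounds with a small \emph{relative} error, and these come from the eigenvector equations.

\section{Upper bound on the total number of steps}\label{sec:upper}

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, for every symmetric tridiagonal matrix $T$ of order $n$ with $\|T\|\le1$ and every $0<\eps\le1/16$,
\[
N(T,\eps)\le C\,n\log\log(1/\eps).
\]
\end{thm}

The proof occupies this section. All the constants are explicit so that the inequalities can be checked, and none has been optimized.

\subsection{Effect of a deflation on the eigenvector components}

We use the following fact, which underlies the $\sin\theta$ theorem \cite{DK}. Let $A$ and $B$ be symmetric, with the spectrum of $A$ in an interval and the spectrum of $B$ at distance at least $\Delta$ from that interval. Then
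\begin{equation}\label{eq:sylv}
\|X\|\le\|AX-XB\|/\Delta\qquad\text{for all }X .
\end{equation}
Indeed, after a shift the interval is $[-\rho,\rho]$, and then $\|XB\|\ge(\rho+\Delta)\|X\|$ while $\|AX\|\le\rho\|X\|$.

For a closed interval $J$, let $J_\delta$ denote its closed $\delta$-neighborhood.

\begin{lem}\label{lem:defl}
Let $T$ be unreduced with $\alpha=\alpha_1$ and $0<\beta=\beta_1\le\eps$. Let $\mu$ and $\widehat\mu$ be the spectral measures before and after the deflation.
\begin{enumerate}
\item[(i)] If $J$ is a closed bounded interval at distance $d\ge\eps$ from $\alpha$, then
\[
\widehat\mu(J_{2\eps})\ge\frac{d^2}{4\beta^2}\,\mu(J).
\]
\item[(ii)] For all $c\in\R$ and $y>0$,
\[
\widehat\mu\{|\lambda-c|\ge y+2\eps\}\le\frac4{\beta^2}\int_{|\lambda-c|\ge y}(\lambda-\alpha)^2\,d\mu .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\widehat T$ be the deflated matrix and $\widetilde T=\alpha\oplus\widehat T$, so that $T-\widetilde T=\beta(e_1e_2^T+e_2e_1^T)$. For a set $S$, let $P_S$ be the spectral projector of $T$. Let $\widehat P_S$ be that of $\widehat T$, bordered by a zero first row and column. Then $\mu(S)=\|P_Se_1\|^2$ and $\widehat\mu(S)=\|\widehat P_Se_2\|^2$. The first row of the eigenvector equation for $T$ gives
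\begin{equation}\label{eq:row1}
(T-\alpha I)P_Se_1=\beta P_Se_2 .
\end{equation}
For any two sets $S$ and $U$, the remaining rows give
\begin{equation}\label{eq:rows}
TP_S\widehat P_U-P_S\widehat P_U\widetilde T=\beta\,(P_Se_1)(\widehat P_Ue_2)^T .
\end{equation}
If $S$ is an interval and $U$ is at distance at least $2\eps$ from it, we can apply \eqref{eq:sylv} on the ranges of the two projectors. This gives
\begin{equation}\label{eq:cross}
\|P_S\widehat P_U\|\le\frac{\beta}{2\eps}\,\|P_Se_1\|\,\|\widehat P_Ue_2\| .
\end{equation}

(i) Take $S=J$ and $U=\R\setminus J_{2\eps}$. Since $e_2=\widehat P_{J_{2\eps}}e_2+\widehat P_Ue_2$, \eqref{eq:row1} and \eqref{eq:cross} yield
\[
d\,\|P_Je_1\|\le\beta\|P_Je_2\|\le\beta\|\widehat P_{J_{2\eps}}e_2\|+\frac{\beta^2}{2\eps}\|P_Je_1\| .
\]
The claim follows because $\beta^2/(2\eps)\le d/2$.

(ii) Take $S=(c-y,c+y)$ and $U=\{|\lambda-c|\ge y+2\eps\}$. By \eqref{eq:cross},
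\[
\|\widehat P_Ue_2\|\le\|P_{\R\setminus S}e_2\|+\|\widehat P_UP_S\|\le\|P_{\R\setminus S}e_2\|+\tfrac12\|\widehat P_Ue_2\| .
\]
So $\|\widehat P_Ue_2\|\le2\|P_{\R\setminus S}e_2\|$, and \eqref{eq:row1} completes the proof.
\end{proof}

The proof of (i) resembles the argument of \cite[Sec.~3]{HN}. The component in one row is bounded by that row's residual over a large gap, and the bound is fed back into the other rows, at the cost of a quadratic correction to the gap. What matters here is that neither estimate has an additive error term. The lemma applies however small the weights are, and however densely the eigenvalues are packed.

\subsection{Anchors and their persistence}

\begin{defn}
An \emph{anchor} consists of a center $c\in\R$, a scale $g>0$, and one of the two intervals $J=[c+g,c+2g]$ or $J=[c-2g,c-g]$. It \emph{holds} for a probability measure $\mu$, with \emph{strength} $p\ge4$ and \emph{slack} $\delta\in[0,g/4]$, if $\mu(J_\delta)>0$ and
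\begin{equation}\label{eq:anchor}
\mu\{|\lambda-c|\ge y+\delta\}\le\Bigl(\frac{10g}{y}\Bigr)^p\mu(J_\delta)\qquad\text{for all }y\ge20g .
\end{equation}
\end{defn}

An anchor continues to hold if the strength is decreased or the slack is increased, within the stated ranges.

\begin{lem}\label{lem:persist}
Suppose that an anchor $(c,g,J)$ holds for the spectral measure of an unreduced matrix $T$, with strength $p$ and slack $\delta$.
\begin{enumerate}
\item[(i)] We have $\beta_1\le22g$ and $|\alpha_1-c|\le22g$.
\item[(ii)] After a step that is not exact and has $|\sigma-c|\le g/4$, the anchor holds with strength $p+2$ and slack $\delta$.
\item[(iii)] After an exact step with $|\sigma-c|\le g/4$ and the ensuing deflation, it holds with strength $p$ and slack $\delta$.
\item[(iv)] If $0<\beta_1\le\eps$, $|\alpha_1-c|\le g/4$, $p\ge20$ and $\delta+2\eps\le g/4$, then after the deflation it holds with strength $p-16$ and slack $\delta+2\eps$.
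\end{enumerate}
\end{lem}

\begin{proof}
Write $\xi=|\lambda-c|-\delta$, and let $y\ge20g$. By \eqref{eq:anchor},
\[
\int_{\xi\ge y}\xi^2d\mu=y^2\mu\{\xi\ge y\}+\int_y^\infty2x\,\mu\{\xi\ge x\}\,dx\le\frac p{p-2}\,y^2\Bigl(\frac{10g}y\Bigr)^p\mu(J_\delta).
\]
If $|a-c|\le g/4$ and $\xi\ge20g$, then $|\lambda-a|\le\xi+g/2\le1.025\,\xi$. Since $p/(p-2)\le2$, we obtain
\begin{equation}\label{eq:tail}
\int_{\xi\ge y}(\lambda-a)^2d\mu\le2.2\,y^2\Bigl(\frac{10g}y\Bigr)^p\mu(J_\delta).
\end{equation}

(i) Take $a=c$ and $y=20g$ in \eqref{eq:tail}. Then
\[
(\alpha_1-c)^2+\beta_1^2=\int(\lambda-c)^2d\mu\le(20.25g)^2+55g^2<(22g)^2 .
\]

(ii) We have $|\lambda-\sigma|\le2.5g$ on $J_\delta$, and $|\lambda-\sigma|\ge y/2$ where $\xi\ge y$. By \eqref{eq:measure}, the ratio $\mu\{\xi\ge y\}/\mu(J_\delta)$ is multiplied by at most $(5g/y)^2$.

(iii) The atom that is removed lies in none of the sets in \eqref{eq:anchor}, so the ratios do not change.

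(iv) The interval $J_\delta$ is at distance at least $g/2\ge\eps$ from $\alpha_1$. Lemma~\ref{lem:defl}(i) gives
\[
\widehat\mu(J_{\delta+2\eps})\ge\frac{g^2}{16\beta_1^2}\,\mu(J_\delta)>0 .
\]
Combining this with Lemma~\ref{lem:defl}(ii) and \eqref{eq:tail}, we get
\[
\frac{\widehat\mu\{|\lambda-c|\ge y+\delta+2\eps\}}{\widehat\mu(J_{\delta+2\eps})}
\le64\cdot2.2\,\frac{y^2}{g^2}\Bigl(\frac{10g}y\Bigr)^p=14080\Bigl(\frac{10g}y\Bigr)^{p-2}.
\]
The last expression is at most $(10g/y)^{p-16}$, because $14080<2^{14}$ and $10g/y\le1/2$.
\end{proof}

\subsection{Long phases create anchors}

Set
\[
K=66+\bigl\lceil199\ln\ln(200/\eps)\bigr\rceil .
\]

\begin{lem}\label{lem:create}
Suppose that a phase contains the steps $t,t+1,\dots,t+K$. Then there are $s\in[t,t+K]$ and an anchor with center $a_s$ and scale $g$, where
\begin{equation}\label{eq:scale}
400\,b_s\le g<400\,b_t,
\end{equation}
that holds for $\mu_s$ with strength $4$ and slack $0$.
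\end{lem}

\begin{proof}
We have $b_i>\eps$ for $t\le i\le t+K$, so none of the steps $t,\dots,t+K-1$ is exact. For $t+66\le s\le t+K$, define
\[
F_s(x)=\mu_s\{|\lambda-a_s|\ge x\},\qquad W_s=\max_{x\ge400b_s}x^{132}F_s(x).
\]
The maximum exists because $F_s$ is upper semicontinuous and vanishes for large $x$. Let it be attained at $g_s$. We bound $W_s$ from below, deduce that $g_s$ is the scale of an anchor, and then show that $g_s<400b_t$ for some $s$.

\emph{A lower bound on $W_s$.} Let $u=s-64$ and $x_0=b_u/2$. By \eqref{eq:decay}, $x_0\ge400b_s$. The variance of $\mu_u$ is $4x_0^2$, so
\[
3x_0^2\le\int_{|\lambda-a_s|\ge x_0}(\lambda-a_s)^2d\mu_u
=\int_{|\lambda-a_s|\ge x_0}(\lambda-a_s)^2\prod_{i=u}^{s-1}\frac{(\lambda-\sigma_i)^2}{r_i^2}\,d\mu_s ,
\]
where we used \eqref{eq:measure}. By \eqref{eq:drift}, $|\sigma_i-a_s|\le80b_u=160x_0$. Hence $|\lambda-\sigma_i|\le161|\lambda-a_s|$ on the domain of integration. Also $r_i\ge b_{i+1}\ge b_s/2$ by \eqref{eq:decay}. Since $F_s(x)\le W_sx^{-132}$ for $x\ge x_0$, it follows that
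\[
3x_0^2\le\Bigl(\frac{322}{b_s}\Bigr)^{128}\int_{|\lambda-a_s|\ge x_0}|\lambda-a_s|^{130}d\mu_s\le\Bigl(\frac{322}{b_s}\Bigr)^{128}\frac{66\,W_s}{x_0^2}.
\]
Using $x_0\ge400b_s$ once more, we conclude that
\begin{equation}\label{eq:Wlow}
W_s\ge(b_s/400)^{132}.
\end{equation}

\emph{The anchor.} By \eqref{eq:Wlow}, $F_s(g_s)>0$. By maximality, $F_s(y)\le(g_s/y)^{132}F_s(g_s)$ for all $y\ge g_s$. In particular $F_s(2g_s)\le F_s(g_s)/2$. So one of the two intervals $J$ with center $a_s$ and scale $g_s$ has $\mu_s(J)\ge F_s(g_s)/4$. For $y\ge20g_s$ we then have
\[
F_s(y)\le4(g_s/y)^{132}\mu_s(J)\le(10g_s/y)^4\mu_s(J).
\]
Thus $(a_s,g_s,J)$ holds for $\mu_s$ with strength $4$ and slack $0$.

\emph{The scale must drop.} Put $G=400b_t$, and suppose that $g_s\ge G$ for every $s\in[t+66,t+K]$. Let $t\le i<s$. By \eqref{eq:drift}, $|\sigma_i-a_s|\le80b_t\le g_s/5$. So whenever $|\lambda-a_s|\ge g_s$ we have
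\[
\frac{r_i}{|\lambda-\sigma_i|}\le\frac{\sqrt2\,b_i}{0.8\,g_s}\le\frac{2b_i}{g_s}.
\]
By \eqref{eq:measure}, and because $2(s-t)\ge132$ and $g_s\ge G$,
\begin{equation}\label{eq:Wup}
W_s\le g_s^{132}\prod_{i=t}^{s-1}\Bigl(\frac{2b_i}{g_s}\Bigr)^2\le G^{132}\prod_{i=t}^{s-1}\Bigl(\frac{2b_i}{G}\Bigr)^2 .
\end{equation}
Let $X_i=\ln(G/(2b_i))$ and $\Sigma_s=X_t+\dots+X_{s-1}$. By \eqref{eq:decay}, $X_i\ge\ln100>4$. Comparing \eqref{eq:Wlow} with \eqref{eq:Wup} gives
\[
2\Sigma_s\le132\,(X_s+\ln800)\le396\,X_s .
\]
Hence $\Sigma_s\le198X_s$, and $\Sigma_{s+1}=\Sigma_s+X_s\ge\frac{199}{198}\Sigma_s$. Now $\Sigma_{t+66}>198$, while $b_t\le1$ and $b_{t+K}>\eps$. Therefore
\[
\Bigl(\frac{199}{198}\Bigr)^{K-66}<\frac{\Sigma_{t+K}}{198}\le X_{t+K}\le\ln\frac{200}\eps .
\]
Since $\ln(199/198)\ge1/199$, this contradicts the choice of $K$. So $g_s<G$ for some $s$.
\end{proof}

\subsection{Counting the anchors}

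\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bound is additive over blocks, so we may assume that $T$ is unreduced. Let phase $k$ have $N_k$ steps and output $\theta_k$. For $k\ge2$, define the starting scale of phase $k$ by
\[
B_k=\eps+b_0+|a_0-\theta_{k-1}|,
\]
where $a_0$ and $b_0$ refer to the start of that phase. By \eqref{eq:drift}, all the $a_t$ and $\sigma_t$ of phase $k$, including $\theta_k$, are within $40B_k$ of $\theta_{k-1}$.

\emph{Selecting anchors.} In phase $k$, apply Lemma~\ref{lem:create} with $t=j(K+12)$ for each integer $j$ with $0\le j<\lfloor N_k/(K+12)\rfloor$. This selects a collection of anchors, each attached to its own step $s$. If there are $m$ of them in total, then
\begin{equation}\label{eq:Nm}
N(T,\eps)\le(K+12)(m+n).
\end{equation}
By \eqref{eq:scale} and \eqref{eq:decay}, an anchor selected in a phase $k\ge2$ has scale $g\le800B_k$. If $s$ is the step of an anchor, the next application of the lemma in the same phase has $t\ge s+12$, so that $b_t\le b_s/2$. By \eqref{eq:scale}, the scales of successive anchors within a phase thus decrease by a factor of at least two.

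\emph{Discarding at most $8n$ anchors.} List all the steps and deflations of the run in order. Call a step \emph{bad} if some stretch of consecutive operations beginning with it has fewer than eight times as many steps as deflations. Choose such a stretch for the first bad step, then one for the first bad step after that stretch, and so on. These stretches are disjoint and contain all the bad steps. There are $n$ deflations, so at most $8n$ steps are bad. Call an anchor \emph{good} if its step is not bad.

\emph{The lifetime of a good anchor.} Let $(c,g,J)$ be a good anchor, attached to step $s$ of phase $k_0$. Note that $k_0<n$, since the last phase has no steps. Let $k_1$ be the least $k\in(k_0,n]$ such that
\[
B_{k_0+1}+\dots+B_k>g/1600,
\]
and put $k_1=n+1$ if there is none. From step $s$ to the end of phase $k_1-1$, every shift and every value of $\alpha_1$ is within
\begin{equation}\label{eq:near}
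40b_s+40\sum_{k_0<k<k_1}B_k\le\frac g{10}+\frac g{40}<\frac g4
\end{equation}
of $c$. There are $k_1-k_0$ deflations in this period. Since $B_k\ge\eps$ and $\eps<b_s\le g/400$,
\[
2\eps(k_1-k_0)\le g/800+g/200<g/4 .
\]

We now apply Lemma~\ref{lem:persist}(ii)--(iv) to each operation from step $s$ to the start of phase $\min\{k_1,n\}$. After $S$ steps and $D$ deflations, the anchor holds with strength $4+2S-16D$ and slack $2\eps D$. Here an exact step is handled together with its deflation, and (iii) gives more than is claimed. The hypotheses of the lemma are met: the slack stays below $g/4$, and the strength never falls below $4$ because $s$ is not bad. In particular, the anchor holds at the start of phase $\min\{k_1,n\}$.

If $k_1=n+1$, the spectral measure at that moment is a point mass, and by \eqref{eq:near} it lies within $g/4$ of $c$. This contradicts $\mu(J_\delta)>0$. Hence $k_1\le n$. By Lemma~\ref{lem:persist}(i) and \eqref{eq:near},
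\[
B_{k_1}\le\eps+22g+22g+g/4\le45g .
\]
We call the phases $k_0<k\le k_1$ the \emph{lifetime} of the anchor. We have shown that
\begin{equation}\label{eq:life}
B_k\le45g\quad\text{throughout the lifetime},\qquad\sum_{k\ \text{in the lifetime}}\frac{B_k}g>\frac1{1600}.
\end{equation}

\emph{Charging the anchors to the phases.} Fix $k$, and consider the good anchors whose lifetime contains $k$. Take two of them, with scales $g$ and $g'$, the second selected later than the first. We claim that $g'\le g/2$. If they were selected in the same phase, this was shown above. Otherwise the second was selected in a phase $k_0'$ with $k_0<k_0'<k\le k_1$, where $k_0$ and $k_1$ belong to the first. Then $B_{k_0'}\le g/1600$, and so $g'\le800B_{k_0'}\le g/2$.

By \eqref{eq:life}, each of these anchors has $B_k/g\le45$. Their scales decrease geometrically, so the sum of $B_k/g$ over them is at most $90$. Summing over $k$ and using the second part of \eqref{eq:life}, we see that there are at most $1600\cdot90\,n$ good anchors. Hence $m\le144008\,n$. The theorem now follows from \eqref{eq:Nm}, since $K=O(\log\log(1/\eps))$.
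\end{proof}

\section{Sharpness}\label{sec:lower}

We give two examples that can be analyzed exactly. The first shows that Theorem~\ref{thm:main} has the right order. The second shows that it has no counterpart for a single phase.

\subsection{The total number of steps}

\begin{thm}\label{thm:total}
For every $n\ge3$ there is a symmetric tridiagonal matrix $T$ of order $n$ with $\|T\|=1$ such that, for all $0<\eps\le1/16$,
\[
N(T,\eps)\ge\lfloor n/3\rfloor\,\max\bigl\{1,\ \log_5\log_{16}(1/\eps)\bigr\}.
\]
\end{thm}

\begin{proof}
Consider a step on an unreduced matrix of order three and norm one. In the notation of the proof of Lemma~\ref{lem:HP}, we have $\bar\alpha_1\bar\alpha_2=\beta_1^2$ and $|\bar\alpha_2|\le2$. Hence
\[
D:=|\det(T-\sigma I)|=\beta_2^2|\bar\alpha_1|\ge\tfrac12\beta_1^2\beta_2^2 .
\]
So the step is not exact, and $r\ge\min_j|\lambda_j-\sigma|\ge D/4$.

Let $w_1,w_2,w_3$ be the masses of $\mu$. The Gram determinant of $1,\lambda,\lambda^2$ with respect to $\mu$ is
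\[
\Pi^2=w_1w_2w_3\prod_{i<j}(\lambda_i-\lambda_j)^2 .
\]
By \eqref{eq:measure}, and since $\beta_1\beta_2\ge\Pi$,
\[
\Pi'=\Pi\,r^3/D\ge\Pi D^2/64\ge\Pi^5/256,\qquad\text{that is,}\qquad\Pi'/4\ge(\Pi/4)^5 .
\]
Start from the matrix with zero diagonal and $\beta_1=\beta_2=1/\sqrt2$. It has norm one and $\Pi/4>1/16$. After $t$ steps we therefore have $\beta_1\ge\Pi>16^{-5^t}$. The first phase needs at least one step, and at least $\log_5\log_{16}(1/\eps)$ steps. Let $T$ be the direct sum of $\lfloor n/3\rfloor$ copies of this matrix, padded with zeros.
\end{proof}

Theorems~\ref{thm:main} and~\ref{thm:total} together prove \eqref{eq:goal}.

\subsection{The length of a single phase}

\begin{thm}\label{thm:single}
Let $0<\eps\le2^{-10}$ and $M=\lfloor(\log_2(1/\eps)-10)/4\rfloor$. There is an unreduced matrix of order at most $M+3$ and norm one whose first phase has more than $M$ steps.
\end{thm}

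\begin{proof}
We use a signed version of the lognormal distribution, whose moments go back to Stieltjes \cite{Stieltjes}. Let $\nu$ be the law of $\pm e^Z$, where $Z$ is normal with mean $0$ and variance $2\ln2$, and the sign is independent of $Z$ and positive with probability $3/4$. The moments of $\nu$ are $m_j=2^{j^2}$ for even $j$ and $m_j=2^{j^2-1}$ for odd $j$. They satisfy
\begin{equation}\label{eq:self}
m_{j+2\ell}/m_{2\ell}=16^{j\ell}\,m_j .
\end{equation}

Consecutive orthogonal polynomials have no common zero. So for $n=M+2$ or for $n=M+3$, the $n$-point Gauss rule $\nu_n$ for $\nu$ has no node at $0$. This rule is exact up to degree $2M+3$ at least. For $0\le t\le M$, let $T_t$ be the unreduced matrix of order $n$ with spectral measure
\[
d\mu_t=\lambda^{2(M-t)}\,d\nu_n/m_{2(M-t)} .
\]
The first three moments of a spectral measure determine $\alpha_1$, $\beta_1$ and $\alpha_2$. We have $(m_1,m_2,m_3)=(1,16,256)$, so by \eqref{eq:self} the leading $2\times2$ submatrix of $T_t$ is
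\[
16^{M-t}\matr{1&\sqrt{15}\\ \sqrt{15}&15}.
\]
Its eigenvalues are $0$ and $16^{M-t+1}$, so the shift is $0$. By \eqref{eq:measure}, a step takes $T_t$ to $T_{t+1}$ for $t<M$.

It remains to bound $\|T_0\|$, the largest modulus of a node. The nodes are the eigenvalues of multiplication by $\lambda$, compressed to the polynomials of degree less than $n$. Hence $\|T_0\|^2\le\max_h\int\lambda^2h^2d\nu/\int h^2d\nu$ over such polynomials. The Gram matrix of the normalized monomials $\lambda^i/\sqrt{m_{2i}}$ has entries $2^{-(i-j)^2}$, halved when $i-j$ is odd. Its off-diagonal row sums are less than $2/3$, so its eigenvalues lie between $1/3$ and $5/3$. Since $m_{2i+2}/m_{2i}=2^{8i+4}$ and $i\le M+2$, we get $\|T_0\|^2\le5\cdot2^{8M+20}$.

Run the algorithm on $T_0/\|T_0\|$. For $0\le t\le M$,
\[
b_t\ge\frac{\sqrt{15}\cdot16^{M-t}}{\sqrt5\cdot2^{4M+10}}>2^{-4t-10}\ge\eps ,
\]
so steps $0,\dots,M$ are all carried out before the first deflation.
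\end{proof}

In this example $\beta_1$ decreases by a factor of exactly $16$ in each of the first $M$ steps, although the convergence is ultimately superlinear.

\section{Discussion and future directions}\label{sec:disc}

The proof of Theorem~\ref{thm:main} uses the shift only through Lemma~\ref{lem:HP}. With other constants, it applies to any strategy of real single shifts for which the residual decays geometrically in the sense of \eqref{eq:decay} and the shifts stay close in the sense of \eqref{eq:drift}. So a uniform linear rate within each phase already forces a doubly logarithmic cost per eigenvalue on average.

The constant that our proof gives is very large, and for the tolerances used in double precision the bound \eqref{eq:old} is numerically smaller. Theorem~\ref{thm:main} determines the order of growth. It does not explain the observed figure of about two steps per eigenvalue, and a much smaller constant would be of interest.

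Two features of library implementations are not covered. One is rounding error. The other is that they also split the matrix when an interior off-diagonal entry becomes negligible. Splitting only removes rows from the active block, but it can separate an anchor from the rows in front of it, and Lemma~\ref{lem:defl} does not control this. We expect \eqref{eq:goal} to remain true with splitting, but we have not proved it. An analogue of Lemma~\ref{lem:defl} for an interior cut would be the natural next step. It would also be interesting to know whether a similar argument can amortize the logarithmic cost per deflation of the Hessenberg shifts in \cite{BGS}.

\end{document}
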